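# Distance statistics in large maps of higher genus: length spectra and the Weil–Petersson measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the typical length spectrum of a large quadrangulation of genus $h\ge 2$ when every spectrum is counted once, however many maps realize it. With $n$ faces, shortest loops then have lengths of order $\sqrt n$. After rescaling, they converge in all homotopy classes simultaneously to the lengths of the closed geodesics of a smooth hyperbolic surface, distributed according to the Weil–Petersson measure. The quadrangulations obtained by drawing the spectra with geodesics converge to the same surface as metric measure spaces, which identifies all their multi-point functions. The proof codes spectra by multicurves and generates these exactly from a sequence of random tables of integers.

## 1. Introduction

Random maps are discrete models of fluctuating surfaces, and a central aim of two-dimensional quantum gravity is to identify the continuous geometries that they produce at large size. The best understood case is pure gravity. A uniform quadrangulation with $n$ faces has distances of order $n^{1/4}$ and converges to the Brownian sphere [1], or to a Brownian surface in higher genus [2]. Some of its distance statistics are known exactly. These include the two- and three-point functions on the sphere [3] and, on the torus, Guitter's two-point function and his laws for the two shortest non-contractible loops through a point [4]. Such calculations become heavy as the genus grows, and they only control geodesics that do not cross (see the discussion in [5]). They give no access to the joint behaviour of shortest loops in all homotopy classes.

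The other standard model of random surfaces is a hyperbolic metric drawn from the Weil–Petersson measure [6], which underlies Jackiw–Teitelboim gravity [7]. Several links with maps are known. Short cycles have the same statistics in the two models in a suitable regime of large genus [8]. Weil–Petersson volumes are limits, as $q\to1$, of the amplitudes of a $q$-deformed matrix model [9], and chord diagrams with weight $q$ per crossing are predicted to describe the hyperbolic disc in the same limit [10]. Budd [5] proved that the planar maps of this matrix model, sorted by boundary metric, are enumerated by such chord diagrams. His face weights alternate in sign, and he asked for a model that makes sense up to $q=1$ and for an analogue in other topologies. In a related direction, the number of topological types of curves with at most $n$ crossings was bounded in [11], with the help of geodesics that equidistribute on a fixed hyperbolic surface. To our knowledge, none of these works establishes the convergence of a discrete geometry to the Weil–Petersson surface.

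We prove such a convergence, in every genus $h\ge2$, for an ensemble defined only by distances in maps. Let $S$ be the closed oriented surface of genus $h$. The *length spectrum* of a quadrangulation $Q$ of $S$ is the function $\ell_Q$ giving, for each free homotopy class $\gamma$, the length of a shortest closed walk in $\gamma$. Let $\Sigma_n$ be the set of spectra of quadrangulations with $n$ faces, modulo the mapping class group. As usual for unrooted objects, each element is weighted by the inverse order of its symmetry group. Set

$$d=6h-6,\qquad \lambda=\pi\sqrt{\frac{h-1}{n}}\ .\tag{1.1}$$

Let $P(n)$ be the number of $d$-tuples of integer partitions of total size at most $n$, and let $V_h$ be the orbifold Weil–Petersson volume of the moduli space $\mathcal M_h$. Our results, for $n\to\infty$, are the following.

**(A)** *To a random spectrum $\ell_n$ of $\Sigma_n$ one can attach a hyperbolic metric $X_n$ such that*

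$$\sup_{\gamma\ \text{non-contractible}}\ \left|\frac{\lambda\,\ell_n(\gamma)}{\ell_{X_n}(\gamma)}-1\right|\ \longrightarrow\ 0\quad\text{in probability.}\tag{1.2}$$

*The law of $X_n$ converges to the normalized Weil–Petersson measure on $\mathcal M_h$. The total weight of $\Sigma_n$ is asymptotic to $2^{3-2h}\,V_h\,\lambda^{-d}P(n)$.*

**(B)** *Let $Q_n$ be a straight quadrangulation with spectrum $\ell_n$, as defined in Section 3. Equip its vertices with $\lambda$ times the graph distance and with the uniform probability measure. Then $Q_n$ converges in law, for the Gromov–Hausdorff–Prokhorov topology, to a Weil–Petersson random surface with its hyperbolic distance and normalized area.*

Both statements also hold for bipartite quadrangulations, with the total weight divided by $2^{2h}$. Counting spectra instead of maps thus changes the universality class, from Brownian surfaces to smooth ones.

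Section 2 collects our basic tools, which are laws on tables of integers and their scaling limits. Section 3 recalls the coding of spectra by multicurves. In Section 4 we generate the multicurves with given coordinates exactly. We prove (A) in Section 5 and (B) in Section 6, where we also discuss the one- and two-point functions. Section 7 lists some open questions.

## 2. Basic tools: random tables of integers

Throughout, $q=e^{-\lambda}$ and $\varphi(m)=\prod_{j=1}^m(1-q^j)$ for $0\le m\le\infty$. For a random quantity $\xi$ depending on $\lambda$, we write $\xi\simeq\xi_0$ if, for each $\varepsilon>0$, there is $\kappa>0$ such that

$$\mathbb P(|\xi-\xi_0|>\varepsilon)\le e^{-\kappa/\lambda}$$

for all small $\lambda$.

A *table* is an array of non-negative integers $N_{ij}$ whose rows and columns are linearly ordered. Call $r_i$ and $s_j$ its margins, call $m<\infty$ its total, and put

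$$\operatorname{inv}N=\sum_{i<i',\,j>j'}N_{ij}N_{i'j'} .$$

Draw a permutation $\sigma$ of $m$ letters with weight $q^{\operatorname{inv}\sigma}$. The total weight is $\varphi(m)/(1-q)^m$. Cut the positions and the values into consecutive blocks of sizes $r_i$ and $s_j$, and let $N_{ij}$ count the positions of block $i$ sent into block $j$. An inversion of $\sigma$ not counted by $\operatorname{inv}N$ lies within a block of positions, a block of values, or both. These are enumerated by $q$-multinomials and $q$-factorials, so that $N$ has the law

$$\mathbb P(N)=q^{\operatorname{inv}N}\,\frac{\prod_i\varphi(r_i)\prod_j\varphi(s_j)}{\varphi(m)\prod_{i,j}\varphi(N_{ij})}\ .\tag{2.1}$$

By construction, merging consecutive rows or columns gives a law of the same form.

For a $2\times2$ table $\left(\begin{smallmatrix}u&y\\ z&v\end{smallmatrix}\right)$ we have $\operatorname{inv}N=yz$. We also allow two limiting cases: $u=\infty$ with $y+v$ and $z+v$ prescribed, and $u=v=\infty$ with $y-z$ prescribed. Formula (2.1) remains a probability law in both, the second being the Durfee rectangle identity. In all cases the table has one free parameter, and

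$$\frac{\mathbb P(y+1)}{\mathbb P(y)}=\frac{q^{y+z+1}(1-q^u)(1-q^v)}{(1-q^{y+1})(1-q^{z+1})}\ .\tag{2.2}$$

Suppose that $\lambda$ times the prescribed data tend to those of a real table $\left(\begin{smallmatrix}U&Y\\ Z&V\end{smallmatrix}\right)$ with positive entries, infinite in the same places, and satisfying

$$(1-e^{-U})(1-e^{-V})=(e^Y-1)(e^Z-1)\ .\tag{2.3}$$

The ratio (2.2) decreases with $y$. Its scaling limit is strictly decreasing and equals $1$ at $\lambda y=Y$. The ratio is therefore bounded away from $1$ for $|\lambda y-Y|\ge\varepsilon/2$, and the probabilities decay geometrically beyond that point. Hence *$\lambda y\simeq Y$, and likewise for the other finite entries.*

We next need *periodic* tables. These are invariant under a simultaneous translation of rows and columns, and have total $b\ge1$ per period. Given a cut $x$ of the rows and a cut $x'$ of the columns, set

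$$A=\sum_{i<x,\ j>x'}N_{ij},\qquad B=\sum_{i>x,\ j<x'}N_{ij},\qquad t=A-B .\tag{2.4}$$

We call $t$ the *flux*. Such tables come from bijections $\sigma$ of $\mathbb Z$ with $\sigma(i+b)=\sigma(i)+b$. For a fixed flux, these bijections are coded by the periodic sequence $I_i=\#\{j>i:\sigma(j)<\sigma(i)\}$. The vector $(I_1,\dots,I_b)$ ranges exactly once over the non-negative integer vectors having a zero entry, and its sum is the number of inversions per period [12]. The total weight is therefore $(1-q^b)/(1-q)^b$, and the argument above gives the following. *For any prescribed margins and flux, formula (2.1) is a probability law on periodic tables, provided that products and inversions are taken per period and $\varphi(m)$ is replaced by $1-q^b$.*

We claim that if $\lambda b$ has a positive limit and $\lambda t\to\tau$, then

$$\lambda A\simeq\log(1+e^{\tau})\ .\tag{2.5}$$

To see this, shift the positions so that $A_k=\#\{i\le k:\sigma(i)>0\}$ and $B_k=\#\{i>k:\sigma(i)\le0\}$ satisfy $A_k-B_k=k$. Then $A=A_t$. Since $\sigma(k+1)>0$ exactly when $I_{k+1}\ge B_k$, we have

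$$A_{k+1}=A_k+\mathbf 1\{I_{k+1}\ge A_k-k\}\ .\tag{2.6}$$

The variables $I_1,\dots,I_b$ are independent and geometric, with $\mathbb P(I\ge j)=q^j$, conditioned on an event of probability $1-q^b$. This probability is bounded below, so the conditioning does not affect exponential estimates.

For $k_0=-\lfloor K/\lambda\rfloor$, equation (2.6) gives

$$A_{k_0}\le\sum_{i=1}^b(1+I_i/b)\,\mathbf 1\{I_i>|k_0|\}.$$

For large $K$, Chernoff's bound then yields $\lambda A_{k_0}\le\varepsilon$ outside an exponentially small event. Now cut $[k_0,t]$ into blocks of length about $\delta/\lambda<b$. Outside another such event, the empirical distribution function of the $\lambda I_i$ in each block is within $\delta$ of the exponential one. Across a block starting at $s=\lambda k$, the quantity $a=\lambda A_k\ge s$ then increases by $\delta e^{s-a}+O(\delta^2)$. This is Euler's scheme for $a'=e^{s-a}$. The right-hand side is decreasing and $1$-Lipschitz in $a\ge s$, so errors are not amplified. The solution $\log(1+e^s)$ is small at $s=-K$, and (2.5) follows.

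Both limit statements are uniform for data close to their limits. They therefore apply when the data are themselves random and converge in the sense $\simeq$.

## 3. The coding of length spectra by multicurves

Let $\Gamma=\pi_1(S)$. The circle at infinity of the universal cover depends only on $\Gamma$, so we may speak of geodesics without fixing a hyperbolic metric. A *multicurve* $c$ is a finite sum of unoriented primitive closed geodesics with positive integer multiplicities. The lifts of its components, repeated according to multiplicity, are its *lines*. Two lifts of closed geodesics either coincide or have no common endpoint. We write $\operatorname{cr}(c)$ for the number of $\Gamma$-orbits of crossing pairs of lines and $i$ for the geometric intersection number, so that $i(c,c)=2\operatorname{cr}(c)$. The multicurve is *filling* if $i(c,\gamma)>0$ for all non-contractible $\gamma$.

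The following coding is due in substance to Schrijver [13]. *The formula $\ell=i(c,\cdot)$ is a bijection between spectra of quadrangulations with $n$ faces and filling multicurves with $\operatorname{cr}(c)\le n$.*

Indeed, Schrijver's theorem states that the edges of an Eulerian graph on $S$ can be partitioned into closed walks $C_j$ such that the minimal number of crossings of any class $\gamma$ with the graph is $\sum_j i(C_j,\gamma)$. Applied to the dual of $Q$, it gives $\ell_Q=i(c,\cdot)$ for a filling multicurve $c$, which is unique by Otal's theorem [14]. The left and right push-offs of $C_j$ together cross the dual graph $2|C_j|$ times. Hence $i(c,c)=\sum_j\ell_Q(C_j)\le\sum_j|C_j|=2n$.

Conversely, a filling multicurve has a unique metric $X(c)$ in the Teichmüller space $\mathcal T_h$ minimizing its total length [15]. Draw $c$ with geodesics of $X(c)$, and perturb it slightly so as to separate parallel copies and resolve multiple points, without creating new crossings. The dual map is a quadrangulation with $\operatorname{cr}(c)$ faces, which we call *straight*. Any choice of small perturbation will do. The perturbation can be shrunk without changing the map, so following closed geodesics shows that the spectrum is $i(c,\cdot)$. Finally, adding a bivalent vertex on a diagonal of a face increases the number of faces by one and preserves the spectrum.

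To take limits we use *geodesic currents*, which are $\Gamma$-invariant locally finite measures on unoriented geodesics, with the vague topology. A multicurve is the counting measure of its lines. A metric $X$ defines the *Liouville current* $\Lambda_X=dx\,dx'/(x-x')^2$, written here in the half-plane model. It gives to the geodesics meeting a segment a mass equal to the length of the segment. We use the following results of Bonahon [16]:

- The number $i$ extends to a continuous symmetric bilinear form on currents, and $i(\Lambda_X,\mu)=\ell_X(\mu)$ is the hyperbolic length, positive for $\mu\neq0$.
- The set $\{\mu:\ell_X(\mu)\le1\}$ is compact, and $X\mapsto\Lambda_X$ is a proper embedding.
- We have $i(\Lambda_X,\Lambda_{X'})\ge2\pi^2(h-1)$, with equality only for $X=X'$.

The choice (1.1) makes $2\pi^2(h-1)$ equal to $2\lambda^2n$.

Suppose that $\lambda c_n\to\Lambda_X$. By compactness, $i(\lambda c_n,\mu)/\ell_X(\mu)\to1$ uniformly in $\mu\ne0$. In particular $c_n$ is eventually filling. Taking $\mu=\Lambda_{X'}$ shows that $X(c_n)\to X$, and taking $\mu=\gamma$ gives

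$$\sup_\gamma\left|\frac{\lambda\, i(c_n,\gamma)}{\ell_{X(c_n)}(\gamma)}-1\right|\to0\ .\tag{3.1}$$

We finally introduce coordinates. Fix a pants decomposition $\gamma_1,\dots,\gamma_{3h-3}$. We call the lifts of these curves *cuffs*, and the components of their complement *regions*. For each $j$, choose an oriented cuff $\beta_j$ above $\gamma_j$. Choose also an endpoint $x_j$ of another cuff of the region on its left, and an endpoint $x'_j$ of another cuff of the region on its right. Among the lines crossing $\beta_j$, let $A$ count those with left endpoint before $x_j$ and right endpoint after $x_j'$, and let $B$ count those in the opposite situation. The coordinates of $c$ are

$$b_j=i(c,\gamma_j),\qquad t_j=A-B\ .\tag{3.2}$$

We call $(b,t)$ *admissible* if all $b_j\ge1$ and the three numbers $b_j$ around each pair of pants have an even sum. Filling multicurves have admissible coordinates. There are $2h-3$ independent parity conditions, so admissible points have density $2^{3-2h}$. A Dehn twist along $\gamma_j$ changes $t_j$ by $\pm b_j$ and fixes the other coordinates.

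The same definitions apply to $\Lambda_X$. If $\beta_j$ runs from $0$ to $\infty$, so that $x_j<0<x_j'$, integration gives

$$t_j=\log\frac{|x_j|}{x'_j},\qquad A=\log(1+e^{t_j})\ .\tag{3.3}$$

Thus $b_j=\ell_X(\gamma_j)$, and $t_j$ is the Fenchel–Nielsen twist, up to a sign and an additive function of the lengths. By Wolpert's formula [17], *the coordinates $(b,t)$ identify $\mathcal T_h$ with $\mathbb R_{>0}^{3h-3}\times\mathbb R^{3h-3}$, and the Weil–Petersson measure $dX$ with Lebesgue measure.*

## 4. Exact generation of multicurves

We now construct a random multicurve with given admissible coordinates and with probability proportional to $q^{\operatorname{cr}(c)}$. On the disc, $q$-multinomial counts of chords between boundary segments, and the Liouville equation for their limit, are known [10, 18]. Here the lines are closed, and we recover them from the counts of their finite pieces, somewhat as necklaces are recovered from words in [19].

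Consider an invariant family of disjoint geodesics that is dual to a tree. We shall use two such families: the cuffs, and the leaves defined below. A *$k$-chain* is an unoriented path of $k$ edges in the tree, and $N(w)$ is the number of lines crossing all members of the chain $w$. The *table of $w$* has entries $N(awa')$, where $a$ and $a'$ run over the one-step extensions at the two ends of $w$. Both sets of extensions are ordered from the same side of $w$ to the other. The margins are the numbers $N(aw)$ and $N(wa')$. *Two lines whose common chain is exactly $w$ cross if and only if they form an inversion of this table.*

We call *level $k$* the data of $N$ on chains of length at most $k$. Our basic step produces level $k+1$ from level $k$. For each orbit of $(k-1)$-chains, independently, it draws a table with the prescribed margins and the law (2.1).

Let $\Psi_k$ be the product of $\varphi(N(w))$ over orbits of $k$-chains, and let $J_k$ be the total number of inversions in their tables. In both trees, no chain is reversed by the group, and chains of length at least two have trivial stabilizer. Each orbit of $k$-chains therefore occurs exactly twice as a margin, and the step has probability $q^{J_{k-1}}\Psi_k^2/(\Psi_{k-1}\Psi_{k+1})$. Starting from level 2, we reach a given level $K+1$ with probability

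$$q^{J_1+\dots+J_{K-1}}\ \frac{\Psi_2}{\Psi_1}\ \frac{\Psi_K}{\Psi_{K+1}}\ .\tag{4.1}$$

**One pair of pants.** The trace of a multicurve inside a pair of pants is a *system* $\mathbf a$. This is a finite collection of non-peripheral primitive closed geodesics and of arcs, with multiplicities. An arc $\alpha$ is an orbit of 2-chains of cuffs, and $m_\alpha$ denotes its multiplicity. Let $\operatorname{cr}(\mathbf a)$ count the orbits of pairs of lifts with four distinct and linked ends, an end being either a cuff or a point at infinity. We fix the numbers $b_1,b_2,b_3$ of arc ends on the three boundaries, with even sum.

Orient the cuffs of a region so that the region lies on their left. Cut the pair of pants into two ideal triangles, each spiralling to all three boundaries, so that the lifted vertices are the forward endpoints of the cuffs. The lifted sides are the *leaves*. They form three orbits and are dual to a trivalent tree.

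An oriented chain of leaves spells a word in the letters L and R, according to whether the vertex cut off in each triangle lies on the left or on the right. Chains spelling a single repeated letter, including single leaves, are called *fans*. The leaves issuing from the forward endpoint of a cuff accumulate on that cuff, and following them towards it spells LLL… An arc is thus a line of the tree whose word begins with infinitely many R's and ends with infinitely many L's. A non-peripheral closed geodesic has a periodic word using both letters. The count $N(w)$ is finite when $w$ is not a fan, and we set $N(w)=\infty$ for fans.

The table of a fan $w=\mathrm{L}\cdots\mathrm{L}$ has entries

$$u=N(\mathrm Lw\mathrm L)=\infty,\quad y=N(\mathrm Rw\mathrm L),\quad z=N(\mathrm Lw\mathrm R),\quad v=N(\mathrm Rw\mathrm R).$$

For a single leaf $v=\infty$, and $y,z$ do not depend on the direction of travel. For a longer fan, the margins $E(w)=y+v$ and $F(w)=z+v$ are finite. They count the lines that enter the fan just before $w$ and those that exit just after it.

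For $m\ge2$, there are two orbits of fans of $m$ leaves leading to a given boundary. Let $E_m$ and $F_m$ be the sums of $E$ and $F$ over these two orbits. Passing from $m$ to $m+1$ subtracts the same two entries $v$ from both sums, so $E_m-F_m$ is constant. For $m=2$, it is the sum of $y-z$ over the two leaves spiralling to this boundary. For large $m$, it is the number of arc ends on this boundary. Prescribing $b_1,b_2,b_3$ is therefore equivalent to prescribing

$$y-z=\tfrac12(b_1+b_2-b_3)\tag{4.2}$$

on the leaf joining boundaries 1 and 2, and similarly on the other two leaves.

We run the basic step from level 2, where all counts are infinite, using (4.2) for the first tables. Let us check that the outcome is almost surely a system.

First, $F_m$ eventually vanishes. It is non-increasing, and $E_m\ge F_m$. Suppose that $F_m>0$ but that neither orbit has $EF>0$. Then both entries $v$ vanish. At the next length, the counts $E$ keep their first leaf, while the first leaf of the counts $F$ moves back by one, so some orbit has $EF>0$. For such an orbit, $\mathbb P(v=0)=q^{EF}\le q$. Hence a positive $F_m$ decreases within two steps with probability at least $1-q$.

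Next, take $k\ge4$ such that $F_{k-1}=0$ at all three boundaries, and make $N(w)$ copies of each orbit of non-fan $k$-chains. At each orbit of non-fan $(k-1)$-chains, match the copies extending it at one end with the equally many copies extending it at the other end. This produces cycles and paths. A cycle gives a periodic line, hence a multiple of a primitive closed geodesic. A path terminates in both directions with a chain $\mathrm{RL}\cdots\mathrm L$, and continuing with L's turns it into an arc. So level $k$ is that of a system, and the same holds for all later levels. Only finitely many systems have the given level $k$, since it bounds their finite runs of equal letters and their numbers of non-fan $k$-chains. One of them must therefore have all the levels produced. It is unique, because the counts of long chains along a line give the multiplicity of that line.

It remains to evaluate (4.1) for a system $\mathbf a$. We have $\sum_kJ_k=\operatorname{cr}(\mathbf a)$, $\Psi_1=\varphi(\infty)^3$ and $\Psi_2=\varphi(\infty)^6$. Call a run *long* if it exceeds every finite run on the lines of $\mathbf a$. For large $K$, the $K$-chains with $N>0$ are of four kinds:

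- Fans form six orbits at each length.
- Chains on a closed component lie on no other line, and their number of orbits does not depend on $K$.
- Chains on arcs with a long run at exactly one end correspond bijectively to those of length $K+1$, with the same $N$, by prolonging that run.
- Chains with long runs at both ends determine their arc $\alpha$ and have $N=m_\alpha$. Each arc has one more of length $K+1$ than of length $K$.

Hence $\Psi_{K+1}/\Psi_K=\prod_\alpha\varphi(m_\alpha)$, and

$$\mathbb P(\mathbf a)=\varphi(\infty)^3\,\frac{q^{\operatorname{cr}(\mathbf a)}}{\prod_\alpha\varphi(m_\alpha)}\ .\tag{4.3}$$

**Gluing the pants.** Draw independent systems in the $2h-2$ pairs of pants. Their arcs give level 2 in the tree of cuffs. The table of $\beta_j$ is periodic, with total $b_j$ per period, and we draw it with flux $t_j$. All later tables are finite. Formula (4.1) holds with $\Psi_1=\prod_j(1-q^{b_j})$ and $\Psi_2=\prod_\alpha\varphi(m_\alpha)$.

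The matching argument now produces only cycles. Every level is thus realized by a multicurve all of whose components cross the pants curves. These multicurves cross them $\sum_jb_j$ times and use finitely many orbits of 3-chains, so they are finite in number. As before, exactly one of them realizes all levels. For large $K$, its distinct geodesics share no $K$-chain, and $\Psi_{K+1}=\Psi_K$. Its conditional probability is therefore

$$q^{\sum_kJ_k}\ \frac{\prod_\alpha\varphi(m_\alpha)}{\prod_j(1-q^{b_j})}\ .\tag{4.4}$$

To obtain $c$, we add the closed components of the systems and, independently for each $j$, a number $\nu_j$ of copies of $\gamma_j$ with probability $(1-q^{b_j})q^{b_j\nu_j}$.

For a crossing pair of lines of $c$, exactly one of three situations occurs. One of the lines is a cuff, or the two lines cross a common cuff, or they have four distinct linked ends in a single region. Consequently

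$$\operatorname{cr}(c)=\sum_jb_j\nu_j+\sum_kJ_k+\sum_{\text{pants}}\operatorname{cr}(\mathbf a).$$

Multiplying the probabilities, we find that *the procedure produces each multicurve with coordinates $(b,t)$ with probability*

$$\mathbb P(c)=\varphi(\infty)^{d}\,q^{\operatorname{cr}(c)}\ .\tag{4.5}$$

These probabilities sum to one for every $q\in(0,1)$. Comparing coefficients, *exactly $P(n)$ multicurves with given admissible coordinates satisfy $\operatorname{cr}(c)\le n$.*

## 5. Scaling limit of the length spectrum

Fix $X\in\mathcal T_h$, and let the admissible point $(b,t)$ vary so that $(\lambda b,\lambda t)$ tends to the coordinates of $X$. Write $\Lambda(w)$ for the $\Lambda_X$-mass of the geodesics crossing all members of $w$. We first show that, under (4.5),

$$\lambda N(w)\simeq\Lambda(w)\quad\text{for every chain } w \text{ of at least two cuffs.}\tag{5.1}$$

The point is that *every $2\times2$ table of Liouville masses satisfies (2.3).* Take two arcs of the unit circle with disjoint interiors, and cut each in two. This gives three points on each arc. The $3\times3$ matrix of chord lengths $2\sin\frac{\theta'-\theta}2$ between these points has rank two. The mass of a product of two arcs is the logarithm of a cross-ratio of chord lengths. After rescaling rows and columns, the matrix therefore becomes

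$$\begin{pmatrix}e^{-U}&1&e^{Y}\\1&1&1\\e^{Z}&1&e^{-V}\end{pmatrix},$$

and the vanishing of its determinant is (2.3). This includes the cases where the arcs share endpoints, in which $U$ or $V$ is infinite.

Consider first the leaves. For $\Lambda_X$, the difference $E_m-F_m$ is again constant. As $m\to\infty$, $F_m$ tends to zero. At the same time $E_m$ tends to the mass per period of the geodesics crossing the cuff, which is the length of the boundary. So $\Lambda_X$ satisfies (4.2), with lengths in place of the $b_j$. By Section 2 and induction on the length, $\lambda N(w)\simeq\Lambda(w)$ for every non-fan chain of leaves.

Now let $w$ be a chain of leaves on an arc $\alpha$, starting with $m$ letters R of its initial tail and ending with $m$ letters L of its final tail. Any other line containing $w$ exits one of the two fans after at least $m$ steps. The lines containing $w$ enter such a fan at the same leaf, so they are not translates of each other along it. Hence

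$$0\le N(w)-m_\alpha\le F_m+F'_m ,$$

where $F_m$ and $F_m'$ refer to the two ends of $\alpha$. As $m\to\infty$, the Liouville values of $F_m$ and $F'_m$ vanish, and $\Lambda(w)$ decreases to $\Lambda(\alpha)$. This proves (5.1) for 2-chains of cuffs.

Tables of cuffs have infinitely many rows and columns, which we handle with a simple remark. If non-negative quantities satisfy $\xi_a\simeq\Lambda_a$ for each $a$, and also $\sum\xi_a\simeq\sum\Lambda_a<\infty$, then every partial sum converges in the same sense. Indeed, lower bounds hold for the partial sum and for its complement. The remark applies to our margins, because $\Lambda_X$-almost every geodesic crosses infinitely many cuffs in both directions.

In the periodic table of a cuff, the flux at any pair of cuts differs from $t_j$ by partial sums of margins. After multiplication by $\lambda$, it thus converges to its Liouville value. By (2.5) and (3.3), so does the corresponding quantity $A$. Each entry is an alternating sum of four such quantities, which gives (5.1) for 3-chains. For a longer chain, merge the rows and columns of the relevant table into a $2\times2$ table at arbitrary cuts. Its margins converge by induction and the remark, so its entries converge by (2.3). Taking differences completes the proof of (5.1).

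**From chains to currents.** We next establish a deterministic fact. *If $\operatorname{cr}(c_n)\le n$ and $\liminf\lambda N(w)\ge\Lambda(w)$ for every chain of at least two cuffs, then $\lambda c_n\to\Lambda_X$.*

The intervals at infinity behind the cuffs at depth $k$ from a fixed region are disjoint and cover almost all of the circle. They shrink uniformly as $k$ grows. The lines joining two of them are counted by some $N(w)$. Hence

$$\liminf\int f\,d(\lambda c_n)\ge\int f\,d\Lambda_X$$

for every continuous $f\ge0$ with compact support.

Any geodesic has a neighbourhood $O$ for which there is a non-empty open set $O'$ such that all pairs in $O\times O'$ cross, within a fixed compact set. Then $c_n(O)\,c_n(O')\le C\operatorname{cr}(c_n)=O(\lambda^{-2})$. As $\lambda c_n(O')$ is bounded below, $\lambda c_n(O)$ is bounded above. The sequence $\lambda c_n$ is thus relatively compact, and each of its limits has the form $\Lambda_X+\mu$ with $\mu$ a current. By continuity of $i$,

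$$2\pi^2(h-1)=2\lambda^2n\ \ge\ i(\Lambda_X+\mu,\Lambda_X+\mu)\ \ge\ 2\pi^2(h-1)+2\ell_X(\mu),$$

so that $\mu=0$.

It follows, by contradiction, that for any neighbourhood of $\Lambda_X$, finitely many inequalities $\lambda N(w)\ge\Lambda(w)-\varepsilon$ together with $\operatorname{cr}(c)\le n$ force $\lambda c$ into that neighbourhood when $n$ is large. By (4.5) and (5.1), the number of multicurves with $\operatorname{cr}(c)\le n$ that violate one of these inequalities is at most

$$q^{-n}\varphi(\infty)^{-d}e^{-\kappa/\lambda}=\exp\big(2\lambda n-\kappa/\lambda+o(\sqrt n)\big).$$

Here we used $\log\varphi(\infty)\sim-\pi^2/6\lambda$. On the other hand, the Hardy–Ramanujan estimate for partitions of $\lfloor n/d\rfloor$ gives $P(n)\ge\exp(2\lambda n-o(\sqrt n))$. We obtain:

**(C)** *Among the $P(n)$ multicurves with coordinates $(b,t)$ and at most $n$ crossings, all but a vanishing proportion have $\lambda c$ in any given neighbourhood of $\Lambda_X$.*

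Since this holds along every convergent sequence of rescaled coordinates, it is uniform on compact subsets of $\mathcal T_h$.

**Passing to moduli space.** We need the following bound, a variant of one of Aougab and Souto [11]:

$$\ell_{X(c)}(c)\le4\sqrt{\pi(h-1)\operatorname{cr}(c)}\ .\tag{5.2}$$

To prove it, build the straight quadrangulation from unit squares and let $\rho|dz|$ be the conformal hyperbolic metric. Each component of $c$ is the core of a cylinder of width one, and its geodesic length is at most the integral of $\rho$ over that cylinder. The cylinders cover each square twice, so the total length is at most $2\int\rho$. The Cauchy–Schwarz inequality and $\int\rho^2=4\pi(h-1)$ give (5.2).

Put $W_n=2^{3-2h}\lambda^{-d}P(n)$, and let $f$ be continuous with compact support in $\mathcal T_h$. If $X(c)$ lies in this support and $\operatorname{cr}(c)\le n$, then (5.2) confines $\lambda c$ to a compact set of currents. So $(\lambda b,\lambda t)$ lies in a fixed bounded box. The points of this box with some $\lambda b_j\le\eta$ carry $O(\eta W_n)$ multicurves. At each of the other points, (C) shows that $X(c)$ is close to the metric with coordinates $(\lambda b,\lambda t)$ for nearly all $c$. We are left with a Riemann sum, and letting $\eta\to0$ gives

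$$\frac1{W_n}\sum_{c\ \text{filling},\ \operatorname{cr}(c)\le n}f(X(c))\ \longrightarrow\ \int_{\mathcal T_h}f\,dX\ .\tag{5.3}$$

Every continuous compactly supported function $G$ on $\mathcal M_h$ is the sum of the translates of such an $f$ under the mapping class group. The sum in (5.3) is then the weighted sum of $G(X(c))$ over $\Sigma_n$, and the limit is the orbifold integral of $G$.

It remains to show that no weight escapes to infinity. By Mumford's compactness theorem, it suffices to bound the number of classes for which $X(c)$ has a closed geodesic shorter than $\varepsilon$. We use Bers' theorem and the collar lemma [20]. The surface $X(c)$ has a pants decomposition with lengths bounded in terms of $h$ only, and for small $\varepsilon$ this decomposition contains the short geodesic. Each crossing of a pants curve costs $c$ the width of its collar. By (5.2), all the $\lambda b_j$ are therefore bounded, and one of them is at most some $\eta(\varepsilon)$ tending to zero with $\varepsilon$. Up to mapping classes there are finitely many pants decompositions, and Dehn twists reduce us to $0\le t_j<b_j$. The number of classes in question is thus $O(\eta(\varepsilon)^2W_n)$, uniformly in $n$.

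This proves the assertions of (A) on the total weight and on the law of $X_n=X(c)$. The same counting gives a further conclusion.

**(D)** *Let $\delta_n(c)$ be invariant under mapping classes. Suppose that $\delta_n(c_n)\to0$ whenever $\operatorname{cr}(c_n)\le n$ and $\lambda c_n$ tends to a Liouville current, along any subsequence of sizes. Then $\delta_n\to0$ in probability on $\Sigma_n$.*

Indeed, by (C), the multicurves with $|\delta_n(c)|>\varepsilon$ contribute $o(W_n)$ to the sum in (5.3), and the thin part has just been controlled. Applying (D) to (3.1) gives (1.2), which completes the proof of (A).

**The bipartite case.** A spectrum is that of a bipartite quadrangulation exactly when $c$ vanishes in $H_1(S,\mathbb Z/2)$. This requires all $b_j$ to be even. When they are, the class of $c$ lies in the span of the $[\gamma_j]$, which is a Lagrangian subspace of dimension $h$. The class is determined by the systems, the numbers $\nu_j$ and the fluxes. It changes by $[\gamma_j]$ when $t_j$ increases by one, since the flux is the total winding of the strands in the collar, up to a constant.

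The systems and the $\nu_j$ are drawn independently of $t$ in Section 4. By (4.5), the number of multicurves with these data and at most $n$ crossings does not depend on $t$. As $t$ ranges over a translate of $\{0,1\}^{3h-3}$, the null-homologous multicurves therefore form a proportion exactly $2^{-h}$. The Riemann sum in (5.3) is unchanged, except that the density $2^{3-2h}$ becomes $2^{3-3h}\cdot2^{-h}$. The remaining arguments apply as they stand.

## 6. One- and two-point functions for large straight quadrangulations

We now turn to (B). By (A) and (D), it suffices to treat a deterministic sequence with $\operatorname{cr}(c_n)\le n$ and $\lambda c_n\to\Lambda_X$. We take the perturbations of Section 3 smaller than $1/n$.

The vertices of the lifted quadrangulation are the cells of the arrangement of perturbed lines, any two of which cross at most once. *The graph distance between two cells is the number of lines separating them.* Each separating line must be crossed. Conversely, if a path crosses a line twice, we may reroute it along that line between two consecutive crossings. By parity, any line met by the new portion was met by the old one, so the path becomes shorter.

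Since $X(c_n)\to X$, we may identify the universal covers with the hyperbolic plane so that the induced boundary maps tend uniformly to the identity. The lines, each with mass $\lambda$, then converge to the Liouville measure. The geodesics meeting a disc of radius $\eta$ have mass $O(\eta)$. Hence, uniformly for $p,p'$ in compact sets,

$$\lambda\,\#\{\text{lines separating }p\text{ from }p'\}\ \longrightarrow\ \operatorname{dist}(p,p'),\tag{6.1}$$

whether or not the lines are perturbed. If $p'$ is farther than $R$ from $p$, the initial segment of length $R$ shows that the left side is at least $R-o(1)$. In particular the cells have vanishing diameter.

Choose a point in each cell and minimize over deck transformations. We find that rescaled graph distances are uniformly close to hyperbolic distances on $X(c_n)$. Minimizing over non-trivial deck transformations gives the same conclusion for the shortest non-contractible loop through each vertex.

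For the measure, recall that the intersection point of two geodesics sends $\Lambda_X\otimes\Lambda_X$ to $\pi/2$ times the area. A small open disc $D$ therefore contains at least $(\frac\pi4\operatorname{area}D-o(1))\lambda^{-2}$ crossings. It meets $O(1/\lambda)$ lines, so by Euler's formula it contains as many cells, up to $O(1/\lambda)$. The total number of vertices is at most

$$n=\tfrac\pi4\operatorname{area}(X)\,\lambda^{-2}.$$

The lower bounds thus exhaust the total mass, and the uniform measure on vertices converges to the normalized area. This proves (B).

As a consequence, the mutual distances between any number of uniform vertices converge jointly, together with their shortest loops and the whole spectrum. Let us make the two statistics of [4] more explicit.

By Mirzakhani's integration formula [6], the mean number of simple closed geodesics with length in $d\ell$ is $\varrho_h(\ell)\,d\ell$, where

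$$\varrho_h(\ell)=\frac{\ell}{2V_h}\Big(V_{h-1,2}(\ell,\ell)+\sum_{j=1}^{h-1}V_{j,1}(\ell)\,V_{h-j,1}(\ell)\Big)\tag{6.2}$$

and the $V_{j,k}$ are the orbifold volume polynomials. For $r\le2\operatorname{arcsinh}1$, the points lying on a non-contractible loop of length at most $r$ form disjoint collars [20]. Around a geodesic of length $\ell$, the half-width $s$ of the collar is given by $\cosh s=\sinh(r/2)/\sinh(\ell/2)$, and its area is $2\ell\sinh s$. In this range of $r$, *the probability that the shortest non-contractible loop through a uniform vertex of $Q_n$ has length at most $r/\lambda$ tends to*

$$p_1(r)=\frac1{2\pi(h-1)}\int_0^r\ell\,\sqrt{\frac{\sinh^2(r/2)}{\sinh^2(\ell/2)}-1}\ \ \varrho_h(\ell)\,d\ell\ .\tag{6.3}$$

At small $r$,

$$p_1(r)\sim\frac{\varrho_h'(0)}{6\pi(h-1)}\,r^3 ,$$

whereas the exponent is $6$ for uniform toroidal maps [4].

Similarly, the probability that two uniform vertices are within distance $r/\lambda$ tends to the mean relative area of a ball of radius $r$ in a Weil–Petersson surface. By dominated convergence, this behaves at small $r$ as

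$$p_2(r)\sim\frac{r^2}{4(h-1)}\ ,$$

in place of the $r^4$ law of pure gravity.

## 7. Conclusion

We have shown that a typical length spectrum of a large quadrangulation of genus $h\ge2$ is that of a Weil–Petersson random hyperbolic surface. Equivalently, a typical topological type of filling multicurve with at most $n$ crossings equidistributes on such a surface. The two ingredients of the limit have separate origins. Constant curvature comes from the saddle point (2.3) of the random tables. The Weil–Petersson measure comes from the fact that the normalization in (4.5) does not depend on the coordinates.

Our ensemble is not the uniform measure on maps, and the law of the full spectrum of a Brownian surface is not addressed here. Statement (A) applies to any map realizing the spectrum, but (B) concerns the straight ones only. We do not know the limit of a map chosen uniformly among all realizations with the fewest faces.

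Other questions remain. The torus has no pants decomposition and its spectra are coded by lattice polygons, so it calls for a different method. The restriction to connected curves may change the density on moduli space, and would require control of the number of components. Finally, the tables of Section 4 give direct access to fluctuations around the hyperbolic metric. It would be interesting to compute these, and to compare our enumeration at fixed $q$ with the $q$-deformed volumes of [9].
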